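\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^N}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title[Unbounded sets of constant nonlocal mean curvature]{Unbounded sets of constant nonlocal mean curvature: a priori estimates, a half-space theorem and rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We investigate unbounded smooth open sets $E\subset\Rn$ which solve
$$
\mathrm{P.V.}\int_{\Rn}\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{N+s}}\,dy=H\quad\text{for all }x\in\pa E,
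\leqno{(\mathcal P_H)}
$$
where $s\in(0,1)$ and $H\neq0$ is a constant. For solutions lying in a half-space, we obtain a universal local bound on the fractional perimeter and show that they cannot be epigraphs. We then prove that, for $N\le3$, every such solution is a symmetric bigraph over a hyperplane parallel to the boundary of the half-space. In any dimension, if $E\subset\R^k\times C$ with $k\le2$ and $C$ a closed convex set containing no line, then $E$ is rotationally symmetric about a translate of $\R^k$. For $k=0$ the set is a ball, and for $k=1$ this is the nonlocal counterpart of the symmetry theorem of Korevaar, Kusner and Solomon. We assume no periodicity, no connectedness and no bound on curvature or area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This article deals with sets of constant nonlocal mean curvature:
\begin{equation}\tag{$\mathcal P_H$}\label{P}
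\mathrm{P.V.}\int_{\Rn}\big(\chi_{E^c}(y)-\chi_E(y)\big)K(x-y)\,dy=H\quad\text{for all }x\in\pa E,
\end{equation}
where $N\ge2$, $s\in(0,1)$, $H\in\R$ and $K(z)=|z|^{-N-s}$. By a \emph{solution} we mean a nonempty open set $E\subset\Rn$ which satisfies \eqref{P} and which, near each boundary point, is the subgraph of a $C^3$ function in suitable coordinates. Nothing uniform is required of these functions. Problem \eqref{P} is the Euler--Lagrange equation, under a volume constraint, of the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}.

The limit $s\to1$ corresponds to embedded surfaces of constant mean curvature. Alexandrov \cite{A} proved that the compact connected ones are spheres. For connected properly embedded surfaces in $\R^3$ with $H\ne0$, Meeks \cite{M} excluded those of finite topology with a single end. Korevaar, Kusner and Solomon \cite{KKS} showed that those contained in a solid cylinder are surfaces of revolution. Surfaces in a half-space were studied by Ros and Rosenberg \cite{RR}.

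For \eqref{P}, bounded solutions are balls. This is due to Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW} and to Ciraolo, Figalli, Maggi and Novaga \cite{CFMN}; see Bucur and Fragal\`a \cite{BF} for other kernels. There are also many unbounded solutions, such as periodic bands \cite{CFSW}, Delaunay-type cylinders \cite{CFW1} and lattices of near-balls \cite{CFW2}. Cabr\'e, Csat\'o and Mas \cite{CCM} proved cylindrical symmetry for the minimizers of a periodic variational problem (see also \cite{DPDV}). To our knowledge, it has remained open whether general unbounded solutions obey symmetry theorems like the classical ones. The obstruction is a loss of compactness: moving planes may first touch at infinity, where no curvature or area estimate is available. In the present work we set out
\begin{itemize}
\item to bound the fractional perimeter of a solution lying in a half-space, using only the equation;
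\item to rule out solutions in a half-space which are monotone in the normal direction;
\item to prove that solutions in half-spaces and slabs of $\R^2$ and $\R^3$ have a mirror symmetry;
\item to prove that solutions in cylinders and pointed cones are rotationally symmetric in every dimension.
\end{itemize}

\medskip
Write $\Rn_+=\{x_N>0\}$ and, for $R>0$,
\begin{gather*}
P(R)=\int_{E\cap B_R}\int_{B_R\setminus E}K(x-y)\,dy\,dx,\\
V(R)=|E\cap B_R|,\qquad V_*(R)=\int_E\Big(1+\frac{|x|}R\Big)^{-N-s}dx .
\end{gather*}
We begin with the a priori estimate.

\begin{theorem}[Perimeter estimate]\label{t:per}
There are $C,L>1$, depending only on $N$ and $s$, such that every solution $E\subset\Rn_+$ of \eqref{P} satisfies, for all $R>0$,
\begin{align}
P(R)&\le C\big(|H|+R^{-s}\big)V_*(R),\label{per1}\\
|H|\,V(R)&\le CP(LR)+CR^{-s}V_*(R).\label{per2}
\end{align}
\end{theorem}

The perimeter bounds of Cinti, Serra and Valdinoci \cite{CSV} rest on stability. In Theorem \ref{t:per} the one-sided confinement takes its place.

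Cozzi, Farina and Lombardini \cite{CFL} showed that entire graphs of constant nonlocal mean curvature have $H=0$. We need a version which allows graphs over arbitrary domains.

\begin{theorem}[Monotone solutions]\label{t:mon}
Let $E\subset\Rn_+$ be a solution of \eqref{P} with $E+te_N\subset E$ for all $t>0$. Then $H=0$.
\end{theorem}

\subsection{Half-spaces and slabs}
Consider the following growth condition on a set $E\subset\Rn_+$:
\begin{equation}\tag{G}\label{G}
\begin{gathered}
\text{for each $T>0$ there is $C_T$ such that, for all $R\ge1$,}\\
\text{$E\cap B_R\cap\{x_N<T\}$ can be covered by $C_TR^2$ unit balls.}
\end{gathered}
\end{equation}

\begin{theorem}[Half-space theorem]\label{t:half}
Let $H\ne0$ and let $E\subset\Rn_+$ be a solution of \eqref{P} satisfying \eqref{G}. Then there are $c>0$ and $u:\R^{N-1}\to[0,c]$ such that
\begin{equation}\label{bigraph}
E=\{(x',x_N):|x_N-c|<u(x')\}.
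\end{equation}
\end{theorem}

Condition \eqref{G} holds for every subset of $\Rn_+$ when $N\le3$.

\begin{corollary}\label{c:3}
Let $N\in\{2,3\}$ and $H\neq0$. A solution of \eqref{P} contained in a half-space lies in a slab, and it is a symmetric bigraph over a hyperplane parallel to the boundary of the half-space.
\end{corollary}

\subsection{Cylinders and cones}

\begin{theorem}[Rotational symmetry]\label{t:rot}
Let $k\in\{0,1,2\}$ with $k<N$, and let $C\subset\R^{N-k}$ be a closed convex set containing no line. Let $H\ne0$ and let $E\subset\R^k\times C$ be a solution of \eqref{P}. Then there are $z_0\in\R^{N-k}$ and a bounded function $u:\R^k\to[0,\infty)$ such that
$$E=\{(y,z)\in\R^k\times\R^{N-k}:|z-z_0|<u(y)\}.$$
In particular, a solution contained in a solid cylinder is a solid of revolution, and a solution contained in a half-cylinder or in a pointed convex cone is a ball.
\end{theorem}

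\begin{remark}
The hypothesis $H\ne0$ serves only to exclude monotone sets, such as a half-space. It can be omitted in Theorem \ref{t:half} if $E$ lies in a slab $\{0<x_N<T\}$, and in Theorem \ref{t:rot} if $C$ is bounded. Unlike in the local case, $\pa E$ need not be connected.
\end{remark}

\begin{remark}
Two questions are left open. We do not prove that the profile $u$ is periodic when $k=1$; in the local case this follows from an ODE. Nor do we decide whether \eqref{G} can be removed when $N\ge4$.
\end{remark}

To prove Theorem \ref{t:half} we cut $E$ into vertical intervals and show that their midpoints all have the same height. Two parallel intervals attract each other in the direction which aligns their midpoints. This sign underlies continuous Steiner symmetrization \cite{Br,CHVY}, and it also enters the interval inequality used in \cite{OA} for the Lane--Emden conjecture. Our additional ingredient is Lemma \ref{l:key}, which bounds the cost of a cut-off however many intervals a line carries.

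Section 2 collects two basic facts about \eqref{P}. Theorems \ref{t:per} and \ref{t:mon} are established in Sections 3 and 4. Section 5 treats Theorem \ref{t:half}, and Theorem \ref{t:rot} is deduced from it in Section 6.

\medskip
{\bf Notations}:
\begin{itemize}
\item We write $x=(x',x_N)$, and $B_R$ is the ball of radius $R$ centred at the origin.
\item $\nu$ is the outer unit normal of $E$, and $\sigma$ is the surface measure on $\pa E$.
\item In estimates, $C$ denotes a positive constant which depends only on $N$ and $s$ unless stated otherwise. We write $a\sim b$ if $a/C\le b\le Ca$.
\end{itemize}

\section{Preliminaries}

\subsection{Regularization of the curvature}
For $\eps>0$ put
$$K_\eps(z)=(\eps^2+|z|^2)^{-\frac{N+s}2},\qquad h_\eps=(1-2\chi_E)*K_\eps\in C^\infty(\Rn).$$
Note that $|D^jK_\eps(z)|\le C|z|^{-N-s-j}$ for $j\le2$, uniformly in $\eps$.

\begin{lemma}[Approximation]\label{l:reg}
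If $E$ solves \eqref{P}, then $h_\eps|_{\pa E}\to H$ in $C^1_{loc}(\pa E)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Near a given boundary point we may assume, after a rotation, that $E=\{x_N<g(x')\}$ with $g\in C^3$. Let $\eta$ be a smooth radial cut-off with small support, equal to $1$ near $0$. The kernels $(1-\eta)K_\eps$ converge in $W^{1,1}(\Rn)$, so their contribution to $h_\eps$ converges in $C^1(\Rn)$. By symmetry, the contribution of $\eta K_\eps$ at $(x',g(x'))$ is
\begin{align*}
&-2\int_{\R^{N-1}}\int_0^{g(x'+z')-g(x')}(\eta K_\eps)(z',t)\,dt\,dz'\\
&\qquad=-\int_{\R^{N-1}}d\int_0^1(\eta K_\eps)\big(z',g(x')-g(x'-z')+\lambda d\big)\,d\lambda\,dz',
\end{align*}
where $d=g(x'+z')+g(x'-z')-2g(x')$. Both $d$ and $\nabla_{x'}d$ are $O(|z'|^2)$. Hence the last integrand and its $x'$-gradient are $O(|z'|^{2-N-s})$ uniformly in $\eps$, and this bound is locally integrable in $\R^{N-1}$. They also converge uniformly away from $z'=0$. This gives convergence in $C^1$. The same formula with $K\chi_{\{|z|>\eps\}}$ in place of $K_\eps$ identifies the limit with the principal value in \eqref{P}.
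\end{proof}

\subsection{First variation}
The next identity is standard (cf. \cite{FFMMM}).

\begin{lemma}[First variation]\label{l:var}
If $E$ solves \eqref{P} and $X\in C^1_c(\Rn,\Rn)$, then
$$H\int_E\dv X\,dx=\int_E\int_{E^c}b_X(x,y)K(x-y)\,dy\,dx,$$
where
$$b_X(x,y)=\dv X(x)+\dv X(y)-(N+s)\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.$$
\end{lemma}

\begin{proof}
The divergence theorem in $E$ and in $E^c$ gives
$$\int_{\pa E}h_\eps\,X\cdot\nu\,d\sigma=\int_E\int_{E^c}\Big[\dv_x\big(X(x)K_\eps(x-y)\big)+\dv_y\big(X(y)K_\eps(x-y)\big)\Big]dy\,dx.$$
The integrand on the right is bounded by a multiple of $K(x-y)$, and it vanishes unless $x$ or $y$ lies in $\supp X$. Since $\pa E$ is locally smooth and $s<1$, dominated convergence applies. On the left we use Lemma \ref{l:reg}.
\end{proof}

\section{A priori estimate of the perimeter}

\begin{proof}[{\bf Proof of Theorem \ref{t:per}}]
The set $E/R$ solves \eqref{P} with constant $HR^s$, so we may take $R=1$. Write $V_*=V_*(1)$ and
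$$\theta=\frac{x-y}{|x-y|},\qquad a(\theta)=2-(N+s)\theta_N^2 .$$

\noindent{\bf Step 1:} {\em For every $f\in H^{s/2}(\Rn)$,}
\begin{equation}\label{fourier}
\iint(f(x)-f(y))^2a(\theta)K(x-y)\ge(1-s)\iint(f(x)-f(y))^2K(x-y).
\end{equation}
For some $c_0>0$ and all $\lambda>0$ we have
$$\int(1-\cos z\cdot\xi)\,\lambda K(z',\lambda z_N)\,dz=c_0|(\xi',\xi_N/\lambda)|^s.$$
Adding this identity and its $\lambda$-derivative at $\lambda=1$, we find
$$\int(1-\cos z\cdot\xi)\,a\Big(\frac z{|z|}\Big)K(z)\,dz=c_0|\xi|^s\Big(1-s\frac{\xi_N^2}{|\xi|^2}\Big).$$
Now \eqref{fourier} follows from Plancherel's theorem.

\medskip\noindent{\bf Step 2:} {\em Choice of the vector field.}
Fix $\delta=\frac{1-s}{10(N+s)}$ and a smooth $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,-2]$ and $\eta=1$ on $[-1,\infty)$. Set
$$\zeta(x)=(3-x_N-\delta^2|x'|^2)_+,\qquad\psi=\eta(x_N)\zeta^2,\qquad X=-\tfrac15\eta(x_N)\zeta^5e_N.$$
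Then $X\in C^3_c$, the function $\psi$ is Lipschitz, both are supported in a ball $B_L$, and $\psi\ge1$ on $B_1$. On $\{x_N\ge-1\}$ we have
$$\dv X=\psi^2,\qquad|\nabla X_N-\psi^2e_N|\le5\delta\psi^2.$$
Let $x\in E$ and $|x-y|\le1$, so that $y_N>-1$. By the trapezoid rule,
$$\frac{X_N(x)-X_N(y)}{|x-y|}=\frac{\nabla X_N(x)+\nabla X_N(y)}2\cdot\theta+O(|x-y|^2).$$
Moreover $\psi(x)^2+\psi(y)^2=2\psi(x)\psi(y)+O(|x-y|^2)$. Since $5\delta(N+s)=\frac{1-s}2$, it follows that
\begin{equation}\label{bX}
|b_X(x,y)-\psi(x)\psi(y)a(\theta)|\le\frac{1-s}2\psi(x)\psi(y)+C\min\{1,|x-y|^2\}.
\end{equation}
For $|x-y|>1$ this inequality is trivial. Its left side vanishes unless $x$ or $y$ lies in $B_L$. The integral of $\min\{1,|x-y|^2\}K(x-y)$ over such pairs with $x\in E$ is at most $CV_*$.

\medskip\noindent{\bf Step 3:} {\em Conclusion.}
Let
$$Q=\int_E\int_{E^c}\psi(x)\psi(y)K(x-y),\qquad Q_a=\int_E\int_{E^c}\psi(x)\psi(y)a(\theta)K(x-y).$$
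Then $P(1)\le Q\le CP(L)<\infty$. Lemma \ref{l:var} and \eqref{bX} give
\begin{equation}\label{HQ}
\Big|H\int_E\psi^2-Q_a\Big|\le\frac{1-s}2Q+CV_*.
\end{equation}
As $|Q_a|\le CQ$, this proves \eqref{per2}. Next, the function $f=\psi\chi_E$ satisfies
$$(f(x)-f(y))^2=\psi(x)\psi(y)|\chi_E(x)-\chi_E(y)|+(\psi(x)-\psi(y))(f(x)-f(y)).$$
Because $s<1$, we have $\iint|\psi(x)-\psi(y)|(f(x)+f(y))K(x-y)\le C\int f\le CV_*$. Thus $f\in H^{s/2}(\Rn)$, and \eqref{fourier} yields $Q_a\ge(1-s)Q-CV_*$. Inserting this in \eqref{HQ}, we get $\frac{1-s}2Q\le C(|H|+1)V_*$, which is \eqref{per1}.
\end{proof}

Since $V_*(R)\le CR^N$ and the hypotheses are invariant under horizontal translations, \eqref{per1} has the following consequence.

\begin{corollary}\label{c:per}
Let $E\subset\Rn_+$ solve \eqref{P} and let $T>0$. For every unit ball $B$ which meets $\{0<x_N<T\}$,
$$\int_{E\cap B}\int_{E^c}K(x-y)\,dy\,dx\le C(N,s,H,T).$$
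\end{corollary}

\section{Monotone solutions}

In this section $E$ is as in Theorem \ref{t:mon}, and constants may also depend on $H$. For a ball $B$ set
$$D(B)=\int_{\pa E\cap B}\int_{\pa E\cap B}|\nu(x)-\nu(y)|^2K(x-y)\,d\sigma\,d\sigma.$$

\subsection{Oscillation of the normal}
We use $-\nu_N$ as a supersolution of a truncated Jacobi operator, an idea taken from Cabr\'e and Cozzi \cite{CC}. The passage from stability to an area bound is in the spirit of \cite{CSV}.

\begin{lemma}\label{l:stab}
$D(B_R)\le CR^{-2}V_*(R)$ for all $R\ge1$.
\end{lemma}

\begin{proof}
Take a smooth radial $\eta:\Rn\to[0,1]$, equal to $1$ on $B_2$ and supported in $B_3$. Put $\phi=\eta(\cdot/R)$ and $\widetilde K=\phi K_\eps$. Then
\begin{equation}\label{gradh}
\nabla h_\eps(x)=2\int_{\pa E}\nu(y)\widetilde K(x-y)\,d\sigma(y)+Y(x),\qquad Y=-2\nabla\big(\chi_E*(K_\eps-\widetilde K)\big).
\end{equation}
We have $|Y|+R|\nabla Y|\le CR^{-1-s}$. The monotonicity of $E$ gives $Y_N\le0$ and $w:=-\nu_N\ge0$. By Lemma \ref{l:reg}, the tangential part of $\nabla h_\eps$ tends to $0$. Hence the last component of \eqref{gradh} gives
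\begin{equation}\label{jac}
w(x)\,\pa_\nu h_\eps(x)\ge2\int_{\pa E}w(y)\widetilde K(x-y)\,d\sigma(y)-o(1)\quad\text{as }\eps\to0,
\end{equation}
locally uniformly on $\pa E$.

We have $w\not\equiv0$, since otherwise $\chi_E$ would be independent of $x_N$. If $w(x)=0$ at some point, then \eqref{jac} with $R$ large would give a contradiction. So $w>0$ on $\pa E$.

Multiply \eqref{jac} by $\phi^2/w$, integrate over $\pa E$ and symmetrize in $x$ and $y$. Using
$$\phi(x)^2\frac{w(y)}{w(x)}+\phi(y)^2\frac{w(x)}{w(y)}\ge2\phi(x)\phi(y),$$
we obtain
$$\int_{\pa E}\phi^2\pa_\nu h_\eps\,d\sigma\ge2\iint_{\pa E\times\pa E}\phi(x)\phi(y)\widetilde K(x-y)-o(1).$$
Substitute \eqref{gradh} on the left and set $\Psi(x,y)=(\phi(x)-\phi(y))^2\widetilde K(x-y)$. This gives
\begin{multline}\label{stab}
\iint_{\pa E\times\pa E}\phi(x)\phi(y)|\nu(x)-\nu(y)|^2\widetilde K(x-y)\\
\le\iint_{\pa E\times\pa E}\Psi\,\nu(x)\cdot\nu(y)+\int_E\dv(\phi^2Y)+o(1).
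\end{multline}
The function $\Psi$ is smooth and supported in $B_{6R}\times B_{6R}$, and $|\nabla_x\cdot\nabla_y\Psi|\le CR^{-2}K(x-y)$. By the divergence theorem in $E$ and in $E^c$, the first term on the right of \eqref{stab} equals
$$-\int_E\int_{E^c}\nabla_x\cdot\nabla_y\Psi\le CR^{-2}P(6R).$$
The second term is at most $CR^{-2-s}V(3R)$. We let $\eps\to0$ and apply \eqref{per1}, noting that $V_*(6R)\le CV_*(R)$.
\end{proof}

\subsection{Area estimate}

\begin{lemma}\label{l:area}
For $\rho\ge1$ and $R\ge2\rho$,
$$\sigma(B_R)\le\frac C\rho V(2R)+C_\rho D(B_{2R}),$$
where $C_\rho$ does not depend on $R$.
\end{lemma}

\begin{proof}
Fix $x\in\pa E\cap B_R$ and write $v(r)=|E\cap B_r(x)|$, $a(r)=\sigma(B_r(x))$ and $D_r=D(B_r(x))$. For a.e. $r$ we have $\sigma(\pa B_r(x))=0$ and, by the divergence theorem, $|\int_{B_r(x)}\nu\,d\sigma|\le v'(r)$. Since
$$a(r)^2-\Big|\int_{B_r(x)}\nu\,d\sigma\Big|^2=\frac12\iint_{B_r(x)\times B_r(x)}|\nu(y)-\nu(z)|^2\,d\sigma\,d\sigma,$$
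such radii satisfy
\begin{equation}\label{av}
a(r)^2\le v'(r)^2+(2r)^{N+s}D_r.
\end{equation}

\noindent{\bf Claim:} {\em For one such radius $r<2\rho$ we have $a(r)\le\frac C\rho v(r)+C_\rho D_r$.}

\smallskip
Let $\kappa=\kappa(N)>0$ be small. If $v(\rho)\ge\kappa\rho^N$, choose $r\in(\rho,2\rho)$. Then \eqref{av} gives $a(r)\le C\rho^{N-1}+C_\rho D_r$, and $\rho^{N-1}\le v(r)/(\kappa\rho)$.

Suppose instead that $v(\rho)<\kappa\rho^N$. The function $v(r)/r^N$ is locally Lipschitz and tends to $|B_1|/2>2\kappa$ as $r\to0$. So, on a set of radii $r<\rho$ of positive measure, it lies in $(\kappa,2\kappa)$ and has negative derivative. For these radii $v'(r)\le2N\kappa r^{N-1}$, while the relative isoperimetric inequality gives $a(r)\ge C^{-1}\kappa^{\frac{N-1}N}r^{N-1}$. If $\kappa$ is small enough, then $a(r)\ge2v'(r)$. Now \eqref{av} gives $a(r)^2\le Cr^{N+s}D_r$, and hence $a(r)\le Cr^{1+s}D_r$. This proves the claim.

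By the Besicovitch covering theorem, $\pa E\cap B_R$ is covered by the closures of a countable family of these balls with bounded overlap. Summing the claim over the family proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t:mon}}
\begin{proof}
The function $V(R)R^{-N-s/2}$ is positive for large $R$ and tends to $0$. Taking its maximum points on half-lines $[R_0,\infty)$, we find arbitrarily large $R$ such that $V(\lambda R)\le\lambda^{N+s/2}V(R)$ for all $\lambda\ge1$. For these radii $V_*(R)\le CV(R)$.

For $t>0$, splitting the integral at $|x-y|=t$ gives
$$P(LR)\le Ct^{1-s}\sigma(B_{LR})+Ct^{-s}V(LR).$$
Combine this with \eqref{per2} and Lemmas \ref{l:stab} and \ref{l:area}, and divide by $V(R)$. The result is
$$|H|\le Ct^{1-s}\Big(\frac1\rho+\frac{C_\rho}{R^2}\Big)+Ct^{-s}+CR^{-s}.$$
Letting $R\to\infty$, then $\rho\to\infty$, and finally $t\to\infty$, we obtain $H=0$.
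\end{proof}

\section{Symmetry in a half-space}

\subsection{Interaction of two intervals}
Fix $\varrho>0$ and let $k(t)=(\varrho^2+t^2)^{-\frac{N+s}2}$. All intervals below are open and bounded from below. We denote the midpoint of $I$ by $c_I$, with $c_I=\infty$ for a half-line. If at least one of $I,J$ is bounded, define
\begin{equation}\label{F}
F(I,J)=-\int_I\int_Jk'(t-t')\,dt'\,dt=-F(J,I).
\end{equation}
For $I=(-\ell,\ell)$ we have
$$F(I,J)=-\int_Jg,\qquad g(t)=k(t-\ell)-k(t+\ell).$$
The function $g$ is odd, and positive on $(0,\infty)$. Hence, for $J=(a,b)$,
\begin{equation}\label{Fg}
F(I,J)=\int_{|b|}^{|a|}g(t)\,dt.
\end{equation}
By translation invariance and antisymmetry, it follows that
\begin{equation}\label{sign}
F(I,J)\ \text{has the same sign as}\ c_I-c_J.
\end{equation}

The next lemma bounds the interaction of $I$ with nearly aligned intervals. The bound involves only the interaction of $I$ with lower intervals and with the complement.

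\begin{lemma}\label{l:key}
Let $I$ be a bounded interval, and let $U\subset\R$ be an open set bounded from below, with components $J$. Then
$$\varrho^2\sum_{0<|c_I-c_J|<\varrho}\frac{F(I,J)}{c_I-c_J}\le C\varrho\sum_{c_J\le c_I-\varrho}F(I,J)+C\int_I\int_{\R\setminus U}k(t-t')\,dt'\,dt.$$
\end{lemma}

\begin{proof}
By scaling and translation we may assume $\varrho=1$ and $I=(-\ell,\ell)$. Put $\gamma(t)=g(t)/t$. Since $1+(t+\ell)^2=1+(t-\ell)^2+4t\ell$, we have
$$\gamma(t)\sim\frac{\ell\,k(t-\ell)}{1+(t+\ell)^2}\quad\text{for }t>0.$$
Consequently,
\begin{equation}\label{harn}
\gamma(t)\sim\gamma(t')\quad\text{whenever }t,t'>0\text{ and }|t-t'|\le4.
\end{equation}
Let $\mathcal J$ be the family of components with $|c_J|<1$. We may assume that it is nonempty. Set
$$\beta=\max\Big\{2,\ \sup\big\{|t|:t\in\textstyle\bigcup\mathcal J\big\}\Big\}.$$

\noindent{\bf Claim 1:} {\em $\beta$ is finite, and the left side is at most $C\beta\gamma(\beta)$.}

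\smallskip
If $J\in\mathcal J$ does not contain $0$, then $|t|\le2|c_J|<2$ on $J$. Its term in the sum is therefore at most $2\int_J\gamma$.

At most one $J\in\mathcal J$ contains $0$, so $\beta<\infty$. The moduli of its endpoints differ by $2|c_J|<2$, and both lie in $[\beta-2,\beta]$. By \eqref{Fg} and \eqref{harn}, its term is at most $2\sup_{[\beta-2,\beta]}g\le C\beta\gamma(\beta)$.

If $\beta>4$, this interval contains $[-2,2]$ and is the only member of $\mathcal J$. If $\beta\le4$, the other members contribute at most $2\int_{-2}^2\gamma\le C\gamma(\beta)$. The claim follows.

\medskip\noindent{\bf Claim 2:} {\em With $Z=(-\beta-1,-\beta)$,}
$$\int_Z|g|\le\sum_{c_J\le-1}F(I,J)+C\int_I\int_{\R\setminus U}k(t-t')\,dt'\,dt.$$

A component $J=(a,b)$ which meets $Z$ does not belong to $\mathcal J$, and it lies to the left of the members of $\mathcal J$. Thus $a<-2$ and $b<1$. So $c_J<0$, and since $J\notin\mathcal J$, in fact $c_J\le-1$. Every $t\in J\cap Z$ satisfies $|b|<|t|<|a|$. Hence \eqref{Fg} gives $\int_{J\cap Z}|g|\le F(I,J)$. For $t'\in Z\setminus U$ we use instead
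$$|g(t')|\le\int_I|k'(t-t')|\,dt\le C\int_Ik(t-t')\,dt.$$
This proves Claim 2.

Finally, $\beta\gamma(\beta)\le C\int_Z|g|$ by \eqref{harn}, so the two claims give the lemma.
\end{proof}

\subsection{A Caccioppoli inequality for the midpoints}
Let $E\subset\Rn_+$ be a solution of \eqref{P}, and let $E_{x'}=\{t:(x',t)\in E\}$. Consider the set of pairs $(x',I)$, where $I$ is a component of $E_{x'}$. On this set define the $\sigma$-finite measure $\mu$ by
$$\int f\,d\mu=\int_{\R^{N-1}}\sum_If(x',I)\,dx'.$$
From now on $I$ denotes an interval over $x'$, and $J$ an interval over $y'$. For $\eps\ge0$ and $x'\ne y'$, let $F_\eps(I,J)$ be given by \eqref{F} with $\varrho^2=\eps^2+|x'-y'|^2$. Then $k(t)=K_\eps(x'-y',t)$, where $K_0=K$.

\begin{proposition}\label{p:cacc}
There is $\delta_0=\delta_0(N,s)\in(0,\frac12)$ with the following property. Let $\tau>0$, and let $\omega:\R^{N-1}\to[0,\tau]$ have compact support and Lipschitz constant at most $\delta_0$. Put
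$$\psi(I)=(\omega(x')-c_I)_+,\qquad m=\frac{|\omega(x')-\omega(y')|}{|x'-y'|},\qquad E_\omega=E\cap\big(\supp\omega\times(0,2\tau)\big).$$
Define $G_\eps(I,J)=F_\eps(I,J)\big(\psi(J)-\psi(I)\big)$, with $G_\eps=0$ when $\psi(I)=\psi(J)=0$. Then
\begin{equation}\label{cacc}
\iint(G_0)_+\,d\mu\,d\mu\le C\int_{E_\omega}\int_{E^c}m^2K(x-y)\,dy\,dx.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1:} {\em $\iint G_\eps\,d\mu\,d\mu\to0$ as $\eps\to0$.}

\smallskip
If $\psi(I)>0$, then $I=(a,b)\subset(0,2\tau)$ and $x'\in\supp\omega$. The endpoints of such intervals lie in a fixed compact subset of $\pa E$. By the area formula, $\mu(\{\psi>0\})<\infty$. For $\eps>0$ we have $\int|F_\eps(I,J)|\,d\mu(J)\le|I|\,\|\nabla K_\eps\|_{L^1}$, so $G_\eps$ is integrable. Moreover,
$$2\int F_\eps(I,J)\,d\mu(J)=h_\eps(x',b)-h_\eps(x',a).$$
The antisymmetry of $F_\eps$ then gives
$$\iint G_\eps\,d\mu\,d\mu=-\int\psi(I)\big(h_\eps(x',b)-h_\eps(x',a)\big)\,d\mu(I),$$
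and the right side tends to $0$ by Lemma \ref{l:reg}.

\medskip\noindent{\bf Step 2:} {\em Estimate of the negative part.}

\smallskip
Since $G_\eps$ is symmetric, it suffices to consider pairs with $\psi(I)>\psi(J)$ and double the result. Suppose such a pair has $G_\eps(I,J)<0$. Then $c_I>c_J$ by \eqref{sign}, and
$$0<\psi(I)-\psi(J)\le\omega(x')-\omega(y')-(c_I-c_J).$$
So both $c_I-c_J$ and $\psi(I)-\psi(J)$ lie in $(0,m\varrho)$. Therefore
$$(G_\eps)_-(I,J)\le m^2\varrho^2\,\frac{F_\eps(I,J)}{c_I-c_J}\quad\text{and}\quad0<c_I-c_J<\varrho.$$
On the other hand, suppose $\psi(I)>0$ and $c_J\le c_I-\varrho$. Then $\psi(J)-\psi(I)\ge(1-m)\varrho\ge\varrho/2$, and so
$$\varrho F_\eps(I,J)\le2(G_\eps)_+(I,J).$$
For each $y'$ and each $I$ with $\psi(I)>0$, we apply Lemma \ref{l:key} with $U=E_{y'}$. Integrating in $y'$ and $I$ gives
$$\iint(G_\eps)_-\,d\mu\,d\mu\le C\delta_0^2\iint(G_\eps)_+\,d\mu\,d\mu+C\int_{E_\omega}\int_{E^c}m^2K(x-y)\,dy\,dx.$$
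Choose $\delta_0$ so that $C\delta_0^2\le\frac12$. By Step 1, $\limsup_{\eps\to0}\iint(G_\eps)_+$ is bounded by the right side of \eqref{cacc}. Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:half}}
\begin{proof}
{\bf Step 1:} {\em There is $c\in(0,\infty]$ such that $c_I=c$ for $\mu$-a.e. $I$.}

\smallskip
Fix $\tau>0$. In this step constants may depend on $\tau$ and $E$. For large $R$ we apply Proposition \ref{p:cacc} with
$$\omega(x')=\tau\min\Big\{1,\Big(2-\frac{\log|x'|}{\log R}\Big)_+\Big\}.$$
This function equals $\tau$ for $|x'|\le R$ and vanishes for $|x'|\ge R^2$. Put $r(x)=\max\{|x'|,R\}$. Then
$$m\le\frac{2\tau}{r(x)\log R}\quad\text{if }|x-y|\le\frac{r(x)}2,\qquad m\le\frac{2\tau}{r(x)}\quad\text{for all }y.$$
Split $E_\omega$ into the sets $\{2^{j-1}R<r(x)\le2^jR\}$, where $0\le j\le1+\log_2R$. By \eqref{G}, the $j$-th set is covered by $C(2^jR)^2$ unit balls. On each ball we use Corollary \ref{c:per} when $|x-y|\le r(x)/2$, and the bound $\int_{|z|>r/2}K\le Cr^{-s}$ otherwise. Thus the right side of \eqref{cacc} is at most
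$$C\sum_j(2^jR)^2\Big(\frac1{(2^jR\log R)^2}+\frac1{(2^jR)^{2+s}}\Big)\le\frac C{\log R}+\frac C{R^s}.$$
For $|x'|,|y'|\le R$ we have, by \eqref{sign},
$$G_0(I,J)=F_0(I,J)\big((\tau-c_J)_+-(\tau-c_I)_+\big)\ge0.$$
The inequality is strict if $c_I\ne c_J$ and $\min\{c_I,c_J\}<\tau$. Letting $R\to\infty$ and then $\tau\to\infty$, we find that $c_I=c_J$ for almost every pair. This proves Step 1.

\medskip\noindent{\bf Step 2:} {\em Conclusion.}

\smallskip
Since $E$ is locally a smooth subgraph, it is the interior of its closure. Hence an open set which is contained in $E$ up to a null set is contained in $E$. Let $B\subset E$ be any open ball.

If $c=\infty$, almost every nonempty section $E_{x'}$ is a half-line. Then $B+te_N\subset E$ for all $t>0$, so $E+te_N\subset E$. By Theorem \ref{t:mon} this forces $H=0$, contrary to our hypothesis.

Thus $c<\infty$, and almost every nonempty $E_{x'}$ is a single interval centred at $c$. Then $E$ contains the convex hull of $B$ and its mirror image in $\{x_N=c\}$. So every nonempty $E_{x'}$ is an interval centred at $c$. This is \eqref{bigraph}, and $u\le c$ because $E\subset\Rn_+$.
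\end{proof}

\section{Rotational symmetry in cylinders and cones}

\begin{proof}[{\bf Proof of Theorem \ref{t:rot}}]
As $C$ contains no line, its recession cone is pointed. Hence there is a unit vector $e\in\R^{N-k}$ such that $C\cap\{z\cdot e\le T\}$ is bounded for every $T$. After a rigid motion taking $(0,e)$ to $e_N$, the set $E$ lies in $\Rn_+$. It satisfies \eqref{G} because $k\le2$. By Theorem \ref{t:half}, $z\cdot e$ is bounded on $E$. Therefore $E\subset\R^k\times B$ for some ball $B\subset\R^{N-k}$.

Theorem \ref{t:half} now applies in the direction $(0,e)$ for every unit vector $e\in\R^{N-k}$. It provides a number $c(e)$ such that each line parallel to $(0,e)$ meets $E$ either in the empty set or in an interval centred on $\{z\cdot e=c(e)\}$.

Let $z_0$ be the barycentre of one nonempty section $\{z:(y,z)\in E\}$, which is a bounded open set. This section is symmetric about each of the above hyperplanes, so $c(e)=z_0\cdot e$ for all $e$. Consequently every section is invariant under all reflections fixing $z_0$, and it meets every line in an interval. Each nonempty section is thus a ball centred at $z_0$, and its radius $u(y)$ is bounded because $E\subset\R^k\times B$.
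\end{proof}

\begin{thebibliography}{99}

\bibitem{A} A. D. Alexandrov, \emph{Uniqueness theorems for surfaces in the large. V}, Vestnik Leningrad. Univ. 13 (1958).

\bibitem{Br} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. 172 (1995).

\bibitem{BF} D. Bucur and I. Fragal\`a, \emph{Alexandrov theorem for general nonlocal curvatures: the geometric impact of the kernel}, J. Math. Pures Appl. (2024).

\bibitem{CC} X. Cabr\'e and M. Cozzi, \emph{A gradient estimate for nonlocal minimal graphs}, Duke Math. J. 168 (2019).

\bibitem{CCM} X. Cabr\'e, G. Csat\'o and A. Mas, \emph{Existence and symmetry of periodic nonlocal-CMC surfaces via variational methods}, J. Reine Angew. Math. 804 (2023).

\bibitem{CFSW} X. Cabr\'e, M. M. Fall, J. Sol\`a-Morales and T. Weth, \emph{Curves and surfaces with constant nonlocal mean curvature: meeting Alexandrov and Delaunay}, J. Reine Angew. Math. 745 (2018).

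\bibitem{CFW1} X. Cabr\'e, M. M. Fall and T. Weth, \emph{Delaunay hypersurfaces with constant nonlocal mean curvature}, J. Math. Pures Appl. 110 (2018).

\bibitem{CFW2} X. Cabr\'e, M. M. Fall and T. Weth, \emph{Near-sphere lattices with constant nonlocal mean curvature}, Math. Ann. 370 (2018).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019).

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019).

\bibitem{CFMN} G. Ciraolo, A. Figalli, F. Maggi and M. Novaga, \emph{Rigidity and sharp stability estimates for hypersurfaces with constant and almost-constant nonlocal mean curvature}, J. Reine Angew. Math. 741 (2018).

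\bibitem{CFL} M. Cozzi, A. Farina and L. Lombardini, \emph{Bernstein--Moser-type results for nonlocal minimal graphs}, Comm. Anal. Geom. 29 (2021).

\bibitem{DPDV} J. D\'avila, M. del Pino, S. Dipierro and E. Valdinoci, \emph{Nonlocal Delaunay surfaces}, Nonlinear Anal. 137 (2016).

\bibitem{FFMMM} A. Figalli, N. Fusco, F. Maggi, V. Millot and M. Morini, \emph{Isoperimetry and stability properties of balls with respect to nonlocal energies}, Comm. Math. Phys. 336 (2015).

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989).

\bibitem{M} W. H. Meeks III, \emph{The topology and geometry of embedded surfaces of constant mean curvature}, J. Differential Geom. 27 (1988).

\bibitem{OA} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint (2026), github.com/openai/math.

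\bibitem{RR} A. Ros and H. Rosenberg, \emph{Constant mean curvature surfaces in a half-space of $\R^3$ with boundary in the boundary of the half-space}, J. Differential Geom. 44 (1996).

\end{thebibliography}
\end{document}
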